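# Sharp small cap decoupling for curves on boxes with several short sides

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $N^\varepsilon$, the $(\ell^q,L^p)$ small cap decoupling constant of a curve in $\mathbb R^n$ with nonvanishing Wronskians, thickened by a different amount in each coordinate. The result holds for all $n$ and all $2\le q\le p<\infty$. It contains Glidewell's theorem in $\mathbb R^4$ and the small cap theorem of Jeong and Oh, which allows one short side. It gives sharp moments of exponential sums with arbitrary bounded coefficients on boxes with any number of short sides. In particular, it proves Demeter's square-root cancellation conjectures in $\mathbb R^4$ in full.

## 1. Introduction

Let $n\ge2$, and let $I_0\subset[0,1]$ be a compact interval of positive length. Call $\phi\in C^{n+1}(I_0,\mathbb R^n)$ *admissible* if $\phi_1(t)=t$ and
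$$\Delta_k(t):=\det\big(\phi_i^{(j)}(t)\big)_{1\le i,j\le k}\ne0\qquad(t\in I_0,\ 1\le k\le n).$$
Examples are the moment curve $(t,\dots,t^n)$, the curve $(t,t^2,t^{3/2},t^{1/2})$ on $[\frac12,1]$, and all the curves $(t,t^2,\phi_3,\phi_4)$ considered by Demeter in [De].

Given $0\le\rho_1\le\dots\le\rho_n$, put $\Box_\rho=\prod_j[-\rho_j,\rho_j]$ and
$$E_\phi(t,\delta)=\Big\{\sum_{j=1}^nu_j\phi^{(j)}(t):|u_j|\le\delta^j\Big\},\qquad P(t,\delta)=E_\phi(t,\delta)+\Box_\rho .$$
The cap $\phi(t)+P(t,\delta)$ has volume comparable to
$$V(\delta)=\prod_{j=1}^n\max(\delta^j,\rho_j).$$
Thickening by $\Box_\rho$ corresponds to integrating over a box with sides $1/\rho_j$. For caps of length $1/N$, we call the $j$-th side *short* if $1/\rho_j<N^j$. We write $e(y)=e^{2\pi iy}$, and the *spectrum* of a function is the support of its Fourier transform.

### Previous results

**One short side.** The case $\rho=0$ is the theorem of Bourgain, Demeter and Guth [BDG]. Demeter, Guth and Wang [DGW] introduced the problem for the moment curve with $\rho_1=\dots=\rho_{n-1}=0$, and proved sharp small cap estimates for the parabola; see also [FGM]. Guth and Maldague [GM] and Maldague and Oh [MO] settled the $(\ell^p,L^p)$ problem for $n=3$. Jeong and Oh [JO] recently settled it for all $n\ge4$. Wang [Wa] deduced level set estimates from their proof.

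**Two short sides in $\mathbb R^4$.** Let
$$\Omega_{a,b}=[0,N]\times[0,N^2]\times[0,N^a]\times[0,N^b].$$
Demeter [De, Conjectures 1.1 and 8.1] conjectured that, for his curves, $\sum_{l\sim N}e(x\cdot\phi(l/N))$ has square-root cancellation in $L^p$ on boxes of this shape when $11\le p\le12$, $a\ge b\ge0$ and $a+b=p/2-3$. The following cases were known.

- For $p=12$, Bourgain [Bo] proved the case $a=2$, and Demeter proved the range $\frac32\le a\le2$. The case $a=3$ is three-dimensional decoupling.
- Glidewell [Gl] proved a small cap theorem for the moment curve. It gives the range $2\le a\le3$, $0<b\le1$, $11\le p=6+2a+2b\le14$, with bounded coefficients.
- Fang, Fang, Guo and He [FFGH] obtained the conjectured range for the moment curve, with all coefficients equal to $1$, on the positive box $\Omega_{a,b}$. Their proof uses Poisson summation and Gauss sums.

### New results

**Theorem 1.** *Let $\phi$ be admissible, $2\le q\le p<\infty$, and $A,N\ge1$. Let $0\le\rho_1\le\dots\le\rho_n$ with $\rho_1\le1/N$, and let $\mathcal T\subset I_0$ be $1/N$-separated. For $t\in\mathcal T$, let $f_t$ be a Schwartz function with spectrum in $\phi(t)+AP(t,1/N)$. Then for every $\varepsilon>0$,*
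$$\Big\|\sum_tf_t\Big\|_p\le CN^\varepsilon\Big(N^{\frac12-\frac1q}+B(N)\Big)\Big(\sum_t\|f_t\|_p^q\Big)^{1/q},$$
*where*
$$B(N)=\max_{1\le X\le N}X^{1-\frac1q}\Big(\frac{V(1/N)}{V(X/N)}\Big)^{1/p}.$$
*The constant $C$ depends only on $\phi,p,A,\varepsilon$. For $\mathcal T=I_0\cap N^{-1}\mathbb Z$ and large $N$, the estimate is sharp up to the factor $CN^\varepsilon$, for every $\rho,p,q$.*

**Corollary 2.** *Let $\Omega$ be an axis-parallel box with sides $R_1\ge\dots\ge R_n\ge1$, where $R_1\ge N$, and put $\rho_j=1/R_j$. Suppose that the functions $F_t$ have spectra as in Theorem 1 and $\|F_t\|_\infty\le1$. For $p\ge\frac{n(n+1)}2+1$,*
$$\frac1{|\Omega|}\int_\Omega\Big|\sum_tF_t\Big|^p\lesssim_\varepsilon N^\varepsilon\Big(N^{p/2}+\frac{N^p}{\prod_j\min(N^j,R_j)}\Big).$$

The main theorem of [Gl] is the case of the moment curve in $\mathbb R^4$ with $N=R^\beta$, sides $R,R,R,R^\alpha$, and
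$$\tfrac13\le\beta\le\tfrac12,\qquad 0<\alpha\le\beta,\qquad p=6+2(1+\alpha)/\beta\ge11.$$
Already for these boxes, Corollary 2 replaces the condition $\alpha\le\beta$ by $\alpha\le1$.

**Corollary 3.** *Let $\phi$ be admissible, with $\phi_j(t)=t^j$ for $j\le k$, where $1\le k<n$. Let $N$ be a large integer. Put $R_j=N^j$ for $j\le k$, and let $N^{k+1}\ge R_{k+1}\ge\dots\ge R_n\ge1$. For a translate $\Omega$ of $\prod_j[0,R_j]$ and $p\ge2$, set*
$$\mathcal M_p(\Omega)=\sup_{|c_l|\le1}\frac1{|\Omega|}\int_\Omega\Big|\sum_{l\in\mathbb Z\cap NI_0}c_l\,e\big(x\cdot\phi(l/N)\big)\Big|^pdx .$$
*Then $\mathcal D\lesssim\mathcal M_p(\Omega)\lesssim_\varepsilon N^\varepsilon\mathcal D$, where*
$$\mathcal D=N^{p/2}+\frac{N^p}{|\Omega|}\max_{1\le K\le N}K^{1-p}\prod_{j=1}^n\min(K^j,R_j).$$
*The maximum equals $1$ if $p\ge\frac{n(n+1)}2+1$.*

**Corollary 4.** *Let $\phi=(t,t^2,\phi_3,\phi_4)$ be admissible, $0\le b\le a\le3$ and $p\ge2$. For every translate $\Omega$ of $\Omega_{a,b}$, the order of $\mathcal M_p(\Omega)$ is, up to a factor $N^\varepsilon$,*
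$$N^{p/2}+N^{p-3-a-b}+N^{p-3-a-b+(11-p)b/4}+N^{p-3-(p-4)a/3}.$$
*In particular, $\mathcal M_p(\Omega)\lesssim_\varepsilon N^{p/2+\varepsilon}$ whenever $11\le p\le6+2a+2b$.*

This proves both of Demeter's conjectures for all of his curves, for arbitrary bounded coefficients and for every position of the box. It also gives the exact size of the failure below $p=11$ discovered in [De, Theorem 8.2]. For example, the tenth moment has order $N^5+N^{7-a-3b/4}$. For the moment curve with $c_l=1$ on the positive box, the moment can be smaller than this supremum when $p<11$; see [FFGH].

### Method

We use the high-low method [GMW] and the broad-narrow decomposition [BG]. Combining a local multilinear estimate with cone decoupling for the high frequencies is an idea of Guth and Maldague [GM], also used in [Gl] and [JO]. Our argument differs in three ways.

1. We apply the high-low decomposition to a concave function of the local energies. This replaces wave packet pruning.
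2. On the resulting high set, the cone pieces exhibit essentially no cancellation. A refined form of canonical decoupling is then sufficient, and no small cap or square function estimate for a cone is needed.
3. We decouple only down to the stopping scale, and then iterate. The losses combine correctly because $\log B(e^y)$ is convex.

The only deep input is the theorem of [BDG] in dimensions at most $n-1$.

## 2. Preliminaries

### Geometry

**Lemma 5.** *Let $\phi$ be admissible and $0<\delta\le1$. The following hold with constants depending only on $n$, $\|\phi\|_{C^{n+1}}$ and $\min_{k,t}|\Delta_k(t)|$.*

*(a) If $|t'-t|\le\delta$, then $\phi(t')-\phi(t)\in CE_\phi(t,\delta)$ and $E_\phi(t',\delta)\subset CE_\phi(t,\delta)$. This part holds for any $C^{n+1}$ curve with $\Delta_n\neq0$.*

*(b) $|P(t,\delta)|\sim V(\delta)$.*

*(c) For $J=[t,t+\delta]\subset I_0$ there is an invertible linear map $\mathsf T_J$ such that*
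$$\phi^J(s)=\mathsf T_J\big(\phi(t+\delta s)-\phi(t)\big),\qquad s\in[0,1],$$
*is admissible, has all its determinants $\Delta_k\sim1$, and satisfies $\|\phi^J_j-s^j/j!\|_{C^{n+1}}\lesssim\delta$. Moreover $\mathsf T_J\Box_\rho\subset C\Box_{\rho^J}$, where $\rho^J_j=\delta^{-j}\rho_j$.*

*Proof.* Part (a) follows from Taylor's formula, since $E_\phi(t,\delta)$ contains a ball of radius $\sim\delta^n$.

Factor the matrix with columns $\phi'(t),\dots,\phi^{(n)}(t)$ as $\mathsf L\mathsf U$, with $\mathsf L$ lower triangular and $\mathsf U$ unit upper triangular. Admissibility makes this possible, with $\mathsf L^{\pm1},\mathsf U^{\pm1}$ bounded and $\mathsf L_{11}=1$. The maps $\mathsf U^{\pm1}$ send $\prod_j[-\delta^j,\delta^j]$ into a bounded dilate of itself. Since $\rho$ is nondecreasing, $\mathsf L^{\pm1}$ do the same for $\Box_\rho$. Thus $\mathsf L^{-1}P(t,\delta)$ is comparable to a box with sides $\delta^j+\rho_j$. This proves (b).

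For (c), take $\mathsf T_J=\operatorname{diag}(\delta^{-1},\dots,\delta^{-n})\mathsf L^{-1}$. Then $\phi^J_1(s)=s$, and
$$(\phi^J_i)^{(j)}(0)=\delta^{j-i}\mathsf U_{ij}\quad(1\le j\le n),\qquad(\phi_i^J)^{(n+1)}=O(\delta).$$
The $k$-th determinant of $\phi^J$ is $\Delta_k(t+\delta s)/\Delta_k(t)$. The claims follow. ∎

Call $\phi:[0,1]\to\mathbb R^n$ a *model curve* if $\phi_1(t)=t$ and $\|\phi_j-t^j/j!\|_{C^{n+1}}\le c_n$ for all $j$. Here $c_n>0$ is so small that
$$\det\big(\phi_j^{(i)}(t_{ij})\big)_{i,j\le d}\ge\tfrac12\qquad\text{for all }d\le n\text{ and }t_{ij}\in[0,1].\tag{1}$$
Such a $c_n$ exists, because for $\phi_j=t^j/j!$ this matrix is unit triangular with bounded entries.

### Canonical decoupling

We use the following form of the theorem of [BDG]. See [GLYZ] for the formulation with anisotropic boxes and general curves.

**Theorem 6.** *Let $d\ge1$ and $2\le r<\infty$. Let $\Gamma:[0,1]\to\mathbb R^d$ satisfy $\|\Gamma\|_{C^{d+1}}\le A$ and $|\det(\Gamma',\dots,\Gamma^{(d)})|\ge1/A$. Let $S$ be a positive integer. If $h_l$ has spectrum in $\Gamma(l/S)+AE_\Gamma(l/S,1/S)$ for $0\le l<S$, then*
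$$\Big\|\sum_lh_l\Big\|_r^r\lesssim_{d,r,A,\varepsilon}S^{\varepsilon+\left(\frac r2-\frac{d(d+1)}2\right)_+}\Big(\sum_l\|h_l\|_r^2\Big)^{r/2}.$$

The critical case is $r=d(d+1)$. The other cases follow by interpolation with $r=2$ and $r=\infty$.

The same inequality holds for functions on $\mathbb R^n$ whose spectra are mapped into these boxes by a linear surjection $\mathsf R:\mathbb R^n\to\mathbb R^d$. To see this, apply the theorem to $y\mapsto h_l(x+\mathsf R^Ty)$, integrate $x$ over a complementary subspace, and use Minkowski's inequality.

### Weights

For a symmetric convex body $P\subset\mathbb R^n$, put $|x|_P=\sup_{\xi\in P}|x\cdot\xi|$. The unit ball of this norm has volume $\sim|P|^{-1}$.

Fix a Schwartz function $\chi_P\ge0$ with spectrum in $P$, such that $\chi_P\ge1$ on that unit ball and $\chi_P(x)\lesssim_E(1+|x|_P)^{-E}$ for all $E$. Let $\psi_P$ and $\omega_P$ be the probability densities proportional to $\chi_P$ and to $(1+|x|_P)^{-n-1}$, respectively.

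Call $w\ge0$ *$P$-moderate* if
$$w(x+y)\le(1+|y|_P)^{n+1}w(x)\qquad\text{for all }x,y.$$
The following facts are elementary. By John's theorem, their constants do not depend on $P$.

- **(W1)** $\omega_P$ is $P$-moderate. Being $P$-moderate is preserved by sums, by convolution with positive measures, and by enlarging $P$.
- **(W2)** If $w>0$ is $P$-moderate, then $w^a*\chi_P^r\sim_{a,r}|P|^{-1}w^a$ for $a\in\mathbb R$ and $r\ge1$. In particular, $w*\psi_P\sim w$.
- **(W3)** We have $\psi_P\lesssim\omega_P$ and $\omega_P*\omega_P\lesssim\omega_P$. If $g$ has spectrum in a translate of $CP$, then $|g|^2\lesssim_C|g|^2*\omega_P$.

### Conventions for Sections 3 and 4

In these sections $\phi$ is a model curve, $\rho_1=0$, and $N=S^m$ with integers $S\ge2$ and $m\ge1$. Implicit constants may depend on $n,p,A,m$. **The exponents in $S^{O(1)}$ depend only on $n$ and $p$.**

The letter $K$ denotes a power of $S$ in $[1,N]$, and $\mathcal P_K$ is the partition of $[0,1]$ into $K$ equal intervals. For $J\in\mathcal P_K$ with left endpoint $t_J$, write
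$$P_J=P(t_J,1/K),\qquad\psi_J=\psi_{P_J},\qquad\omega_J=\omega_{P_J}.$$
The *children* of $J$ are its subintervals in $\mathcal P_{KS}$. We denote convolution in the variable $x_1$ by $*_1$. Since $\phi_1(t)=t$ and $\rho_1=0$,
$$|ye_1|_{P_J}=|y|/K\qquad(y\in\mathbb R,\ J\in\mathcal P_K).\tag{2}$$

## 3. An estimate for high frequencies

Fix $K$ and put
$$W(\delta)=\prod_{j=1}^{n-1}\max(\delta^j,K\rho_{j+1}).$$

**Lemma 7.** *Let $\mathcal J\subset\mathcal P_K$. For $J\in\mathcal J$, let $w_J$ be integrable and $P_J$-moderate, and let $g_J$ have spectrum in $P_J\cap\{|\xi_1|\ge1/(KS)\}$. Suppose that $|g_J|\le w_J\le1$. Then for $1\le M\le K$,*
$$\Big|\Big\{\Big|\sum_Jg_J\Big|\ge\frac MS,\ \ \sum_Jw_J\le S^3M\Big\}\Big|\lesssim S^{O(1)}\frac{W(1/K)}{M\,W(M/K)}\sum_J\int w_J .$$

The proof is a weighted version of the refined decoupling argument of [GIOW]; compare [CLPY]. Treating thin slices of a cone as cylinders goes back to [PS] and [BD].

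*Proof.* For $0<\delta\le1$, the indices $j\le n-1$ with $\delta^j>K\rho_{j+1}$ form an initial segment $\{1,\dots,d(\delta)\}$. The function $\ell(\delta)=\frac12d(\delta)(d(\delta)+1)$ is nondecreasing, and
$$\log\frac{W(M/K)}{W(1/K)}=\int_{1/K}^{M/K}\ell(\delta)\frac{d\delta}\delta .$$
Put $r=2\ell(M/K)$. If $r=0$, then $W(M/K)=W(1/K)$, and the lemma is Chebyshev's inequality in $L^1$. So assume $2\le r\le n(n-1)$. By monotonicity of $\ell$,
$$\exp\int_{1/K}^1\Big(\frac r2-\ell(\delta)\Big)_+\frac{d\delta}\delta=M^{r/2}\frac{W(1/K)}{W(M/K)}.\tag{3}$$
Discard those $J$ for which $w_J\equiv0$. The remaining weights are positive everywhere.

**Step 1: thin slices.** Put $\Theta=S^{n+1}$ and
$$\tilde w_J(x)=\sup_y\,w_J(x+y)\big(1+|y|_{P_J}/\Theta\big)^{-n-1}.$$
Then $w_J\le\tilde w_J\le\Theta^{n+1}w_J$, and $\tilde w_J$ is $\Theta^{-1}P_J$-moderate.

Use a smooth partition of unity in $\xi_1$, independent of $J$, to write $g_J=\sum_zg_{J,z}$. Here $z$ takes $O(\Theta)$ values, each with $|z|\ge1/(2KS)$, and $|\xi_1-z|\le1/(K\Theta)$ on the spectrum of $g_{J,z}$. Each $g_{J,z}$ is the $x_1$-convolution of $g_J$ with a kernel of size $O\big((K\Theta)^{-1}(1+|y|/(K\Theta))^{-n-3}\big)$. Hence $|g_{J,z}|\lesssim\tilde w_J$ by (2).

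Fix $z$. For $\sigma\in\mathcal P_{S^i}$ with $S^i\le K$, set
$$h_\sigma=\sum_{J\subset\sigma}g_{J,z},\qquad v_\sigma=\sum_{J\subset\sigma}\tilde w_J,\qquad\mathcal E_\sigma=\int|h_\sigma|^rv_\sigma^{1-r/2}.$$
Intervals containing no member of $\mathcal J$ are omitted.

**Step 2: one decoupling.** Let $|\sigma|=\delta>1/K$ and $0\le d\le n-1$. Suppose that either $d=0$, or
$$K\delta\ge S^2\quad\text{and}\quad K\rho_{d+1}\le\delta^d/\Theta.\tag{4}$$
We claim that, with $\sigma'$ ranging over the children of $\sigma$,
$$\mathcal E_\sigma\lesssim D_d\sum_{\sigma'}\mathcal E_{\sigma'},\qquad D_d=S^{\frac1m+\left(\frac r2-\frac{d(d+1)}2\right)_+}.\tag{5}$$
We use Hölder's inequality in the form
$$\Big(\sum a_i^2\Big)^{r/2}\le\Big(\sum v_i\Big)^{r/2-1}\sum a_i^rv_i^{1-r/2}\qquad(a_i\ge0,\ v_i>0).\tag{6}$$
For $d=0$, the claim follows pointwise from Cauchy–Schwarz and (6).

Let $d\ge1$, and let $\pi$ be the projection onto the coordinates $2,\dots,d+1$. Put
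$$\Gamma=\pi(\phi^\sigma)',\qquad\mathsf R=\frac\delta z\,\pi\mathsf T_\sigma .$$
The determinant $\det(\Gamma',\dots,\Gamma^{(d)})$ is the determinant $\Delta_{d+1}$ of $\phi^\sigma$. By Lemma 5(c), $\Gamma$ therefore satisfies the hypotheses of Theorem 6 uniformly.

Let $J\subset\sigma$ and write $t_J=t_\sigma+\delta s_J$. A point of $P_J$ has the form $\xi=\sum_ju_j\phi^{(j)}(t_J)+\xi'$, with $|u_j|\le K^{-j}$, $\xi'\in\Box_\rho$ and $u_1=\xi_1$. Thus
$$\mathsf R\xi=\frac{\xi_1}z\Gamma(s_J)+\sum_{j=1}^{n-1}\frac{u_{j+1}}{z\delta^j}\Gamma^{(j)}(s_J)+\mathsf R\xi'.$$
By (4) and Lemma 5(c),
$$\Big|\frac{u_{j+1}}{z\delta^j}\Big|\le2S(K\delta)^{-j}\le2S^{-j},\qquad|\mathsf R\xi'|\lesssim KS\delta^{-d}\rho_{d+1}\le S^{-n}.$$

On the spectrum of $g_{J,z}$ we have $\xi_1/z=1+O(S^{-n})$. By Lemma 5(a) for $\Gamma$, the map $\mathsf R$ sends the spectrum of $h_{\sigma'}$ into $\Gamma(l/S)+CE_\Gamma(l/S,1/S)$, where $t_{\sigma'}=t_\sigma+\delta l/S$.

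On all of $P_J$ we have $|\xi_1/z|\le2S$, so $|\mathsf R\xi|\lesssim S$. Hence $\mathsf R$ sends the symmetric convex body
$$\Pi=\Theta^{-1}\operatorname{conv}\bigcup_{J\subset\sigma}P_J$$
into a ball of radius $O(S^{-n})$ about the origin.

It follows that Theorem 6 applies to the functions $\chi_\Pi(\cdot-y)h_{\sigma'}$, for each $y\in\mathbb R^n$. Together with (6), it gives
$$v_\sigma(y)^{1-r/2}\int\chi_\Pi(x-y)^r|h_\sigma(x)|^rdx\lesssim D_d\sum_{\sigma'}v_{\sigma'}(y)^{1-r/2}\int\chi_\Pi(x-y)^r|h_{\sigma'}(x)|^rdx.$$
The weights $v_\sigma$ and $v_{\sigma'}$ are $\Pi$-moderate by (W1). Integrating in $y$ and using (W2) proves (5).

**Step 3: iteration.** Apply (5) for $\delta=1,S^{-1},\dots,S/K$. When $\delta/\Theta\ge1/K$, take $d=d(\delta/\Theta)$, which is either zero or satisfies (4). In the remaining steps, of which there are at most $n$, take $d=0$. Since $\ell$ is nondecreasing,
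$$S^{(r/2-\ell(\delta/\Theta))_+}\le\exp\int_{\delta/(S\Theta)}^{\delta/\Theta}\Big(\frac r2-\ell(u)\Big)_+\frac{du}u .$$
For the steps of the first kind, these ranges of integration are nonoverlapping subintervals of $[1/(KS),1]$. There are at most $m$ steps in total. So (3) gives
$$\mathcal E_{[0,1]}\lesssim S^{O(1)}M^{r/2}\frac{W(1/K)}{W(M/K)}\sum_J\mathcal E_J .$$
Moreover,
$$\mathcal E_J\lesssim\int\tilde w_J^{1+r/2}\le S^{O(1)}\int w_J.$$

At each point of the set in the lemma, some $z$ satisfies
$$|h_{[0,1]}|^rv_{[0,1]}^{1-r/2}\gtrsim S^{-O(1)}M^{1+r/2}.$$
Chebyshev's inequality and summation over $z$ finish the proof. ∎

## 4. Decoupling down to a stopping scale

For $I\in\mathcal P_N$, let $f_I$ be a Schwartz function with spectrum in $\phi(t_I)+AP_I$. Put
$$f=\sum_If_I,\qquad f_J=\sum_{I\subset J}f_I,\qquad\mathcal N_K=\Big(\sum_{J\in\mathcal P_K}\|f_J\|_p^q\Big)^{1/q}.$$
By Lemma 5(a), $f_J$ has spectrum in $\phi(t_J)+CP_J$, and $P_{J'}\subset CP_J$ when $J'\subset J$.

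**Proposition 8.** *For $2\le q\le p<\infty$ and every real $H\ge1$,*
$$\|f\|_p\lesssim\mathcal N_S+S^{O(1)}\Big(H^{1/2}N^{\frac12-\frac1q}\mathcal N_N+\sum_{H\le K\le N}B(K)\mathcal N_K\Big).$$

*Proof.* Since $\|f\|_p\le S\mathcal N_S$, we may assume that $S$ is large in terms of $n,p,A,m$.

### Step 1: majorants

For $J\in\mathcal P_{S^k}$, let $[0,1]=J_0\supset J_1\supset\dots\supset J_k=J$ be its chain of ancestors. Define
$$\nu_J=\omega_{J_0}*\dots*\omega_{J_k},\qquad F_J=(|f_J|^2*\nu_J)^{1/2}.$$
Then $F_J^2$ is $P_J$-moderate, and
$$\|F_J\|_p\le\|f_J\|_p,\qquad F_J^2*\omega_J\lesssim F_J^2,\qquad|f_J|\lesssim F_J.\tag{7}$$
The first inequality is Young's, and the second follows from (W3). For the third, use $|f_J|^2\lesssim|f_J|^2*\omega_J$ and $\omega_J\lesssim\omega_J*\omega_{J_i}$. The latter holds because $P_J\subset CP_{J_i}$.

For $K<N$, let $\zeta_K$ be the probability density on $\mathbb R$ proportional to $(1+|y|/(KS))^{-n-3}$. For $J\in\mathcal P_K$ with children $J'$, we claim that
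$$F_J^2*_1\zeta_K\lesssim\sum_{J'}F_{J'}^2,\qquad F_J^2\lesssim S\sum_{J'}F_{J'}^2.\tag{8}$$
The density $\zeta_K$ is comparable to a positive function with spectrum in $[-1/(KS),1/(KS)]$, obtained by convolving it with a nonnegative bump having that spectrum. The $\xi_1$-spectrum of $f_{J'}$ lies within $O(1/(KS))$ of $t_{J'}$. So orthogonality in $x_1$, followed by (W3) and (2), gives
$$|f_J|^2*_1\zeta_K\lesssim\sum_{J'}|f_{J'}|^2*_1\zeta_K\lesssim\sum_{J'}|f_{J'}|^2*\omega_{J'} .$$
Convolve with $\nu_J$ and use $\nu_{J'}=\nu_J*\omega_{J'}$. This proves the first claim. The second follows in the same way, with Cauchy–Schwarz in place of orthogonality.

### Step 2: the stopping scale

Let $\Sigma=\sum_{I\in\mathcal P_N}F_I^2$. By (7), Minkowski and Hölder, $\|\Sigma^{1/2}\|_p\le N^{1/2-1/q}\mathcal N_N$. Also $\|\max_{\sigma\in\mathcal P_S}|f_\sigma|\|_p\le\mathcal N_S$, since $q\le p$. It therefore remains to estimate the integral of $|f|^p$ over
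$$\mathcal U=\Big\{|f|>100n\max_{\sigma\in\mathcal P_S}|f_\sigma|,\quad|f|^2>S^4H\Sigma\Big\}.$$

To $x\in\mathcal U$ attach the powers of two $\lambda,L$ determined by
$$\lambda\le|f(x)|<2\lambda,\qquad L\le\frac{\lambda^2}{S\Sigma(x)}<2L.$$
Since $|f|^2\lesssim N\Sigma$ and $S$ is large, we have $S^2H\le L\le N$.

For fixed $\lambda$ and $L$, define
$$\Psi(y)=\min(Ly,\sqrt y,1),\qquad u_J=\Psi(F_J^2/\lambda^2),\qquad G_K=\sum_{J\in\mathcal P_K}u_J .$$
The function $\Psi$ is nondecreasing and concave, with $\Psi(0)=0$. It is therefore subadditive, and $\Psi(cy)\le c\Psi(y)$ for $c\ge1$. In particular, $u_J$ is $P_J$-moderate. By Jensen's inequality, (7) and (8) give
$$u_J*\omega_J\lesssim u_J,\qquad G_K*_1\zeta_K\lesssim G_{KS},\qquad G_K\lesssim SG_{KS}.\tag{9}$$

At a point $x\in\mathcal U$ with parameters $\lambda,L$, we have
$$G_1(x)\gtrsim1,\qquad G_N(x)\le L\Sigma(x)/\lambda^2\le1/S.$$
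Let $\kappa>0$ be a small constant, depending only on $n,A,m$, to be fixed in Step 4. Until then, implicit constants are independent of $\kappa$. We may assume $G_1(x)>\kappa$ and $1/S\le\kappa^{m+1}$. Hence there is $K=S^k<N$ such that
$$G_K(x)>\kappa^{k+1},\qquad G_{KS}(x)\le\kappa^{k+2}.\tag{10}$$
Attach the least such $K$ to $x$.

For $J'\in\mathcal P_{KS}$ we have $u_{J'}(x)<1$. Therefore
$$u_{J'}(x)=\begin{cases}F_{J'}(x)/\lambda&\text{if }F_{J'}(x)>\lambda/L,\\ LF_{J'}(x)^2/\lambda^2&\text{otherwise.}\end{cases}\tag{11}$$
It follows that
$$1\lesssim\sum_{J'}F_{J'}(x)/\lambda\le\kappa+KS/L.$$
For small $\kappa$ this gives $KS\gtrsim L\ge S^2H$, and so $K\ge H$.

Let $U=U(\lambda,L,K)$ be the set of points of $\mathcal U$ with the given parameters. Put $a_j=\max(1/K,\rho_j)$, and tile $\mathbb R^n$ by axis-parallel boxes $Q$ with sides $1/a_j$. Let $\Lambda$ be the union of the tiles that meet $U$.

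For $|J|\le1/K$ we have $P_J\subset C\Box_a$, so $F_J$ and $u_J$ vary by a bounded factor on each tile. Thus
$$G_K\gtrsim\kappa^{k+1},\qquad G_{KS}\lesssim\kappa^{k+2}\qquad\text{on }\Lambda.\tag{12}$$

### Step 3: the density of $U$ in $\Lambda$

We show that
$$|U|\lesssim S^{O(1)}|\Lambda|\prod_{j=1}^n\theta_j,\qquad\theta_j=\min(1,Ka_j/L).\tag{13}$$
Fix a tile $Q$ and a point $x_0\in U\cap Q$. Call $J'\in\mathcal P_{KS}$ *small* if $F_{J'}(x_0)\le\lambda/L$, and *large* otherwise. By (10) and (11), if $\kappa$ is small enough,
$$\sum_{J'\text{ small}}F_{J'}(x_0)^2\le\frac{\lambda^2}L,\qquad\sup_Q\sum_{J'\text{ large}}|f_{J'}|\le C\kappa\lambda\le\frac\lambda{50n}.\tag{14}$$

For $\sigma\in\mathcal P_S$, let $f_\sigma^\flat$ be the sum of the $f_{J'}$ over small $J'\subset\sigma$. On $U\cap Q$ we have
$$\Big|\sum_\sigma f_\sigma^\flat\Big|\ge\frac{3\lambda}4,\qquad\max_\sigma|f_\sigma^\flat|\le\frac\lambda{25n}.$$
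So at each point of $U\cap Q$, at least $2n$ intervals $\sigma$ satisfy $|f_\sigma^\flat|\ge\lambda/(4S)$. Among them we can choose $n$ that are pairwise nonadjacent.

Let $d$ be the largest index with $Ka_d\le L$. It exists because $Ka_1=1$. Fix pairwise nonadjacent $\sigma_1<\dots<\sigma_d$, and consider the map
$$\Phi(t_1,\dots,t_d)=\Big(\sum_{i=1}^d\phi_j(t_i)\Big)_{j\le d},\qquad t_i\in\sigma_i .$$
For $s_i\in\sigma_i$, the mean value theorem for divided differences and (1) give
$$\det\big(\phi_j'(s_i)\big)_{i,j\le d}\gtrsim\prod_{i<l}(s_l-s_i)\ge S^{-d^2}.$$
We can write $\Phi(t)-\Phi(t')=\mathsf A(t-t')$, where the $i$-th column of $\mathsf A$ is the average of $(\phi_j')_{j\le d}$ between $t_i$ and $t_i'$. By multilinearity, $\det\mathsf A\gtrsim S^{-d^2}$. The entries of $\mathsf A$ are bounded, so
$$|\Phi(t)-\Phi(t')|\gtrsim S^{-d^2}|t-t'|.\tag{15}$$

Let $\chi=\chi_{\Box_a/n}(\cdot-x_0)$, so that $\chi\ge1$ on $Q$. For $J_i\in\mathcal P_{KS}$ with $J_i\subset\sigma_i$, the function $\chi\prod_{i\le d}f_{J_i}$ has spectrum in $\sum_i\phi(t_{J_i})+C\Box_a$. By (15), the projections of these centres to $\mathbb R^d$ are $\gtrsim S^{-d^2-1}/K$-separated. Each frequency therefore belongs to $\lesssim S^{O(1)}\prod_{j\le d}(Ka_j)$ of the spectra.

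By (7) and moderateness,
$$\int\chi^2\prod_{i\le d}|f_{J_i}|^2\lesssim|Q|\prod_{i\le d}F_{J_i}(x_0)^2.$$
Plancherel's theorem and (14) now yield
$$\int_Q\prod_{i\le d}|f_{\sigma_i}^\flat|^2\lesssim S^{O(1)}|Q|\,\lambda^{2d}\prod_{j\le d}\frac{Ka_j}L=S^{O(1)}|Q|\,\lambda^{2d}\prod_{j=1}^n\theta_j.$$
Apply Chebyshev's inequality, and sum over the at most $S^d$ choices of the $\sigma_i$ and over the tiles. This proves (13).

### Step 4: the measure of $\Lambda$

Let $\eta$ be a kernel on $\mathbb R$ with $\hat\eta=1$ on $[-1/(KS),1/(KS)]$ and $|\eta|\lesssim\zeta_K$. For $J\in\mathcal P_K$, define
$$\mathcal H_Jv=v*\psi_J-(v*\psi_J)*_1\eta .$$
This operator is bounded on $L^\infty$, and $\mathcal H_Jv$ has spectrum in $P_J\cap\{|\xi_1|\ge1/(KS)\}$. By (W2) and (9),
$$\Big|\sum_J\mathcal H_Ju_J\Big|\ge cG_K-CG_{KS}.$$
By (12), we can now fix $\kappa$ so small that the right side is $\gtrsim\kappa^{k+1}$ on $\Lambda$. From here on we absorb $\kappa$ into the constants, so that
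$$\Big|\sum_J\mathcal H_Ju_J\Big|\gtrsim1\quad\text{on }\Lambda.\tag{16}$$

For powers of two $1\le M\le KS$, put
$$Y_{J,M}=\Big\{\frac1{2M}<u_J\le\frac1M\Big\}.$$
These sets have finite measure, and there are $O(\log S)$ values of $M$. Outside their union we have $u_J\le1/(KS)$. Those parts of the $u_J$ contribute $O(1/S)$ to the sum in (16).

For each $M$, remove from $\mathcal P_K$ the $\lfloor M/S\rfloor$ intervals with the largest norms $\|f_J\|_p$, and call the remaining collection $\mathcal J_M$. It does not depend on $\lambda$ or $L$. For $J\in\mathcal J_M$ we have $\|f_J\|_p^q\le(S/M)\mathcal N_K^q$. Hence
$$\sum_{J\in\mathcal J_M}\|f_J\|_p^p\le(S/M)^{p/q-1}\mathcal N_K^p.\tag{17}$$
The terms $\mathcal H_J(u_J1_{Y_{J,M}})$ with $J\notin\mathcal J_M$ contribute $O(S^{-1}\log S)$ in total to (16). Thus, at every point of $\Lambda$, some $M$ satisfies
$$\Big|\sum_{J\in\mathcal J_M}\mathcal H_J(u_J1_{Y_{J,M}})\Big|\gtrsim\frac1{\log S}.\tag{18}$$

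Fix $M$ and put $M_*=\min(M,K)$, so that $M/S\le M_*\le M$. For $J\in\mathcal J_M$, set
$$g_J=cM\,\mathcal H_J(u_J1_{Y_{J,M}}),\qquad w_J=\tfrac12\Big(1_{Y_{J,M}}*\omega_J+(1_{Y_{J,M}}*\omega_J)*_1\zeta_K\Big).$$
For a small constant $c$ we have $|g_J|\le w_J\le1$. The weight $w_J$ is $P_J$-moderate, and $\int w_J=|Y_{J,M}|$. Since $1_{Y_{J,M}}\le2Mu_J$, (9) and (12) give
$$\sum_Jw_J\lesssim M(G_K+G_K*_1\zeta_K)\lesssim MS\quad\text{on }\Lambda .$$
As $S$ is large, at the points of $\Lambda$ where (18) holds we have $|\sum g_J|\ge M_*/S$ and $\sum w_J\le S^3M_*$. Lemma 7 gives
$$|\Lambda|\lesssim S^{O(1)}\sum_M\frac{W(1/K)}{M_*W(M_*/K)}\sum_{J\in\mathcal J_M}|Y_{J,M}|.\tag{19}$$

### Step 5: combining the two estimates

Put $L_*=\min(L,M_*)$ and $X=\sqrt{L_*M_*}$. Then $1\le X\le M_*\le K$. On $Y_{J,M}$, both $F_J/\lambda$ and $LF_J^2/\lambda^2$ exceed $1/(2SM_*)$. Therefore
$$Y_{J,M}\subset\{F_J\ge\lambda/(2SX)\}.\tag{20}$$

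We claim that
$$\frac{W(1/K)}{M_*W(M_*/K)}\prod_{j=1}^n\theta_j\le\frac{V(1/K)}{X\,V(X/K)}.\tag{21}$$
For $j\ge2$, write $b_j=K\rho_j$. We have
$$X^j\le L_*M_*^{j-1},\qquad\theta_j\le\min\big(1,\max(1,b_j)/L_*\big).$$
Since $M_*\le K$, it follows that
$$\theta_j\max(X^jK^{1-j},b_j)\le\max\big((M_*/K)^{j-1},b_j\big).$$
Multiplying over $j=2,\dots,n$ gives
$$\frac{K^nV(X/K)}X\prod_{j=2}^n\theta_j\le W(M_*/K).$$
Also $W(1/K)=K^nV(1/K)$ and $\theta_1/M_*=1/(LM_*)\le X^{-2}$. This proves (21).

By (13), (19), (20) and (21),
$$|U(\lambda,L,K)|\lesssim S^{O(1)}\sum_M\frac{V(1/K)}{X\,V(X/K)}\sum_{J\in\mathcal J_M}\big|\{F_J\ge\lambda/(2SX)\}\big| .$$
The number $X$ does not depend on $\lambda$. Multiply by $\lambda^p$ and sum over $\lambda\in2^{\mathbb Z}$. Using (7), (17) and $X\le M$, we obtain
$$\sum_\lambda\lambda^p|U(\lambda,L,K)|\lesssim S^{O(1)}\sum_MX^{p-p/q}\frac{V(1/K)}{V(X/K)}\mathcal N_K^p\lesssim S^{O(1)}B(K)^p\mathcal N_K^p.$$
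Summing over the $O(\log S)$ values of $L$ and over $K\ge H$ bounds $\int_{\mathcal U}|f|^p$ as required. ∎

## 5. Proof of Theorem 1

**Properties of $B$.** The function
$$h(y)=\Big(1-\frac1q\Big)y+\frac1p\log V(e^{-y})$$
is convex, and $h'\le1$. Hence
$$\log B(e^y)=h(y)-\min_{[0,y]}h=\int_0^y(h')_+ .\tag{22}$$
This has three consequences.

First, $B\ge1$ is nondecreasing, and $B(cN)\le cB(N)$ for $c\ge1$.

Second, $\log B(e^y)$ is convex. So for $1\le K\le N$,
$$B(K)(N/K)^{\frac12-\frac1q}\le D:=\max\big(N^{\frac12-\frac1q},B(N)\big).\tag{23}$$

Third, let $|J|=1/K_1$. The function $V$ associated with $\rho^J$ is a constant multiple of $V(\cdot/K_1)$. By (22), the corresponding function $B^J$ satisfies
$$B^J(K)=B(K_1K)/B(K_1).\tag{24}$$

**Reductions.** A translation and an isotropic dilation reduce us to $I_0=[0,1]$, after enlarging $A$.

We may also assume $\rho_1=0$. Indeed, if $\xi\in\Box_\rho$, then $\xi_1\phi'(t)\in E_\phi(t,1/N)$, while $\xi-\xi_1\phi'(t)$ lies in $C\Box_\rho$ and has first coordinate zero. This change does not affect $B(N)$.

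Fix a large integer $\mu$, and put $m=\mu^2$ and $S=\lfloor N^{1/m}\rfloor+1$. Then $N<S^m\le2^mN$, and each interval of $\mathcal P_{S^m}$ contains at most one point of $\mathcal T$. By Lemma 5(a), after enlarging $A$ in terms of $m$, we may assume that $N=S^m$ and that the functions are indexed by $I\in\mathcal P_N$, with spectra in $\phi(t_I)+AP_I$.

The theorem is trivial for bounded $N$. By Lemma 5(c), we may thus assume that $\phi^J$ is a model curve whenever $|J|\le1/S$.

**Iteration.** Define $\mathcal N_K$ as before, and put $Z_i=B(S^i)\mathcal N_{S^i}$. Let $1\le i<m$ and $J\in\mathcal P_{S^i}$. The map $\xi\mapsto\mathsf T_J(\xi-\phi(t_J))$ sends the caps over $J$ into bounded dilates of the caps of length $S^i/N$ for $(\phi^J,\rho^J)$.

Apply Proposition 8 to each of these rescaled families, with $H=S^\mu$, and take the $\ell^q$ norm over $J$. By (23), (24) and the monotonicity of $B$,
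$$Z_i\lesssim Z_{i+1}+S^{C_0}\Big(S^{\mu/2}D\mathcal N_N+\sum_{i+\mu\le l\le m}Z_l\Big),$$
where $C_0$ depends only on $n$ and $p$. Since $Z_m\le D\mathcal N_N$, downward induction on $i$ gives
$$Z_i\lesssim S^{C_0(1+(m-i)/\mu)+\mu/2}D\mathcal N_N .$$
There are only $m$ steps, so the implicit constant is independent of $N$. Finally,
$$\|f\|_p\le SZ_1\lesssim S^{1+C_0(1+\mu)+\mu/2}D\mathcal N_N=N^{O(1/\mu)}D\mathcal N_N.$$
Taking $\mu$ large in terms of $\varepsilon$ proves the inequality.

**Sharpness.** Take $f_t=\pm e(x\cdot\phi(t))\chi(x)$, where $\chi$ has spectrum in a ball of radius $cN^{-n}$ about the origin. Averaging over the signs shows that the term $N^{1/2-1/q}$ is necessary.

Next take $X$ consecutive points of $\mathcal T$, starting at $t_0$. For these points put $f_t=e(x\cdot\phi(t))\chi_{P(t,1/N)}(x)$, and put $f_t=0$ for the others. Each nonzero $f_t$ has $\|f_t\|_p^p\sim1/V(1/N)$. By Lemma 5(a), $|\sum f_t|\gtrsim X$ on the set $\{|x|_{P(t_0,X/N)}\le c\}$. By Lemma 5(b), this set has measure $\sim1/V(X/N)$. So the decoupling constant is
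$$\gtrsim X^{1-1/q}\big(V(1/N)/V(X/N)\big)^{1/p}.$$
Every real number in $[1,N]$ is comparable to an available integer $X$, so the term $B(N)$ is necessary. ∎

## 6. Proofs of the corollaries

**Corollary 2.** Let $x_0$ be the centre of $\Omega$. Apply Theorem 1 with $q=p$ to $f_t=\chi_{\Box_\rho/n}(\cdot-x_0)F_t$. Since $\|f_t\|_p^p\lesssim|\Omega|$, the average in question is
$$\lesssim_\varepsilon N^\varepsilon\big(N^{p/2}+NB(N)^p\big).\tag{25}$$
Writing $X=N/K$, we have
$$NB(N)^p=N^pV(1/N)\max_{1\le K\le N}\frac{K^{1-p}}{V(1/K)}.\tag{26}$$
Since $V(1/K)\ge K^{-n(n+1)/2}$ and $V(1)=1$, the maximum is $1$ for $p\ge n(n+1)/2+1$. ∎

To recover the theorem of [Gl], note that each point of its neighbourhood $\mathcal M^4(R^\beta,R)$ has the form $\phi(\xi_1)+u\phi''(\xi_1)+O(1/R)$ with $|u|\le R^{-2\beta}$. Its caps therefore lie in bounded dilates of ours.

**Corollary 3.** Take $\rho_j=0$ for $j\le k$ and $\rho_j=1/R_j$ for $j>k$. Then
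$$V(1/K)^{-1}=\prod_j\min(K^j,R_j)\quad(1\le K\le N),\qquad V(1/N)^{-1}=|\Omega|.$$
By periodicity, the average is unchanged if the first $k$ sides of $\Omega$ are extended to length $N^n$. The dual box of this extended box lies in $CP(t,1/N)$ for every $t$. Multiply each exponential by a cutoff adapted to the extended box, with spectrum in the dual box, and apply Theorem 1 with $q=p$. We obtain (25), and (26) gives the upper bound.

For the lower bound we use, for independent random signs,
$$\mathbb E\Big|\sum_i\pm z_i\Big|^p\ge\Big(\sum_i|z_i|^2\Big)^{p/2}\ge\sum_i|z_i|^p.\tag{27}$$
The first inequality gives $\mathcal M_p(\Omega)\gtrsim N^{p/2}$.

Next, for an integer $1\le X\le cN$, take $\sim N/X$ disjoint blocks of $X$ consecutive integers in $NI_0$. On each block put $c_l=\pm e(-x_0\cdot\phi(l/N))$, with one sign per block, where $x_0$ is the centre of $\Omega$. Put $c_l=0$ elsewhere. The sum over a block starting at $Nt$ has modulus $\gtrsim X$ on
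$$\{x:|x-x_0|_{P(t,X/N)}\le c\}.$$
This set has measure $\sim1/V(X/N)$, and its points satisfy $|x_j-x_{0,j}|\le cR_j$ for $j>k$.

The set is also injective modulo the period lattice $\prod_{j\le k}N^j\mathbb Z\times\{0\}$. Indeed, if $y_j$ is the last nonzero coordinate of a period $y$, then
$$|y|_{P(t,X/N)}\ge(X/N)^j|y\cdot\phi^{(j)}(t)|=(X/N)^jj!\,|y_j|\ge1 .$$
So the integral over $\Omega$ of the $p$-th power of the modulus of each block sum is $\gtrsim X^p/V(X/N)$. By (27),
$$\mathcal M_p(\Omega)\gtrsim\frac{NX^{p-1}}{|\Omega|\,V(X/N)}.$$
Taking $X\sim N/K$ gives the remaining term of $\mathcal D$. ∎

**Corollary 4.** Apply Corollary 3 with $n=4$ and $k=2$. The logarithm of
$$K^{4-p}\min(K^3,N^a)\min(K^4,N^b)$$
is piecewise linear in $\log K$. Its maximum on $[1,N]$ is therefore attained at one of $K=1,\ N^{b/4},\ N^{a/3},\ N$. The first three values give the last three terms in the statement. The value $K=N$ gives $N$, which is at most $N^{p/2}$. For $p\ge11$ the maximum is attained at $K=1$, and the final assertion follows. ∎
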